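\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ind}{\operatorname{ind}}

\title[Resonance at the systole]{Resonance at the systole of a convex body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every convex body in $\R^{2n}$, $n\ge2$, has at least two
closed characteristics, with no assumption on the regularity of its boundary.
In $\R^4$ this settles Ekeland's multiplicity conjecture in its original $C^1$
form. We also prove, in every dimension, that a smooth positively curved convex
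hypersurface is Zoll if all its prime closed characteristics have the same
action. In both proofs, as in the resonance theorem of Hingston and
Rademacher~\cite{HR}, critical levels are bounded from above by a loop product
and from below by a product in cohomology, and the two bounds are played
against each other.
\end{abstract}

\keywords{closed characteristics, convex bodies, Zoll flows, loop product,
critical levels, cohomological index}
\maketitle
\tableofcontents

\section{Introduction and Statement of Results}
\label{sec:intro}

Let $K\subset\R^{2n}=\C^n$ be a \emph{convex body}, that is, a compact convex
set with the origin in its interior. Let $J$ be multiplication by $i$, and let
$\omega(u,v)=\langle Ju,v\rangle$. Denote by $H$ the square of the gauge
function of $K$, so that $\partial K=\{H=1\}$, and by $\partial H$ its
subdifferential. A \emph{closed characteristic} of \emph{action} $a>0$ is a
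Lipschitz map $x:\R/a\Z\to\partial K$ with
\[
\dot x(t)\in J\,\partial H(x(t))\qquad\text{for almost every }t .
\]
Then $\omega(x,\dot x)=2$, so $a$ is the symplectic area enclosed by $x$.
Closed characteristics that differ by a shift of time are identified. If
$\partial K$ is smooth, they are the closed orbits of the Reeb flow.

A closed characteristic is \emph{prime} if it is not an iterate of a shorter
one, and it is a \emph{systole} if it has the least possible action. By
Clarke~\cite{Cl79,Cl81}, every convex body has a systole.

\begin{theorem}\label{thm:second}
\textsc{(Second Orbit Theorem)} Let $n\ge2$. If a convex body in $\R^{2n}$ has
only finitely many systoles, then it has a prime closed characteristic of
larger action.
\end{theorem}

\begin{corollary}\label{cor:two}
Every convex body in $\R^{2n}$, $n\ge2$, has two closed characteristics with
different images.
\end{corollary}

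Ekeland's conjecture~\cite[p.~198]{Ek} predicts at least $n$ prime closed
characteristics on every compact convex hypersurface of class $C^1$ in
$\R^{2n}$. Corollary~\ref{cor:two} proves it for $n=2$, and irrational
ellipsoids show that this is sharp. The corollary also covers polytopes and
Lagrangian products.

Much is known when the boundary is more regular. Ekeland and Lasry~\cite{EL}
found $n$ orbits under a pinching condition. On sufficiently differentiable
positively curved hypersurfaces a second orbit was found by
Ekeland--Lassoued~\cite{ELa}, Ekeland--Hofer~\cite{EH} and Szulkin~\cite{Sz},
and $[n/2]+1$ orbits by Long and Zhu~\cite{LZ}. Smooth star-shaped
hypersurfaces in $\R^4$ carry two orbits by~\cite{CH} and~\cite{GHHM}.
Recently \c{C}ineli, Ginzburg and G\"urel~\cite{CGG} obtained $n$ orbits on all
smooth dynamically convex hypersurfaces.

Except in the pinched case, these proofs use the linearized flow along a closed
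orbit. On a $C^1$ hypersurface there may not even be a flow. The authors
of~\cite[Section~1.1]{CGG} note that their methods need $C^2$ regularity, and
they record the $C^1$ statement in $\R^4$ as an expectation. To our knowledge a
second closed characteristic on a general $C^1$ convex hypersurface was not
known in any dimension.

Our second theorem allows the systoles to form an arbitrary compact set. A
smooth hypersurface is \emph{Zoll} if all orbits of its Reeb flow are closed
and have the same least period.

\begin{theorem}\label{thm:zoll}
\textsc{(Zoll Theorem)} Let $K\subset\R^{2n}$ be a convex body whose boundary
is smooth and has positive definite second fundamental form. If all prime
closed characteristics have the same action, then $\partial K$ is Zoll.
\end{theorem}

For $n=2$ this is contained in a theorem of Cristofaro-Gardiner and
Mazzucchelli~\cite{CM} on contact three-manifolds; see also~\cite{MS} for
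geodesics on $S^2$. The proof in~\cite{CM} uses embedded contact homology, and
that paper raises the question of what happens in higher dimensions. The
closest result in higher dimensions that we know is due to Ginzburg, G\"urel
and Mazzucchelli~\cite{GGM}. They characterize convex Zoll hypersurfaces by the
equality of two min-max values, and they deduce a characterization by the
action spectrum under a pinching condition. Theorem~\ref{thm:zoll} needs
neither pinching nor any nondegeneracy.

Two questions remain open. For $n\ge3$ we obtain two closed characteristics on
a nonsmooth convex body, not the $n$ predicted by Ekeland. We also do not
decide whether all orbits must be closed when the closed ones merely have a
common period.

The use of a loop product to bound critical levels follows Hingston and
Rademacher~\cite{HR}. They confine the
critical levels on the loop space of a sphere between an upper bound, given by
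the Chas--Sullivan product~\cite{CS}, and a lower bound, given by the
cohomology product of~\cite{GH}. The two bounds have the same slope, and this
resonance controls the number of closed geodesics per degree. Here the upper
bound on levels comes from concatenating $p$ loops, where $p$ is a large prime.
The lower bound comes from cup powers in $\Z_p$-equivariant cohomology. If all
prime closed characteristics have the same action, the two bounds agree with
no error term at all, so a single additional direction of descent is a
contradiction. We find one by concatenating arcs that do not quite close up.

Several other ingredients are borrowed. We use Clarke's dual action
principle~\cite{Cl79}, the cohomological index of~\cite{FR,FH}, and Moreau's
proximal map~\cite{Mo}. The count in Lemma~\ref{lem:density} is a
Lusternik--Schnirelmann argument in the style of~\cite{EL,EH}. The idea of
spreading a small displacement over a high iterate goes back to Bangert and
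Klingenberg~\cite{BK} and to Hingston~\cite{Hi}. In the smooth case the
additional direction reflects the jump of Bott's index function at $1$, which
is familiar from~\cite{Ek,LZ}.

\smallskip
\textsc{Organization of the paper}
\smallskip

Section~\ref{sec:discussion} explains the mechanism on examples. In
Section~\ref{sec:levels} we bound the index of a sublevel set by a count of
closed characteristics. Section~\ref{sec:product} introduces the product of
open arcs and estimates the cost of opening a systole. The Second Orbit Theorem
is proved in Section~\ref{sec:second} and the Zoll Theorem in
Section~\ref{sec:zoll}. Appendix~A (Section~\ref{sec:appendix}) collects two
elementary facts about closed characteristics of nonsmooth bodies.

\section{Discussion of the two theorems}
\label{sec:discussion}

Throughout the paper we rescale $K$ so that the systoles have action $1$. This
section is only a guide and is not used in the proofs.

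\smallskip
\textsc{The two counts:}
\smallskip

Let $Y_p$ be the set of loops on which Clarke's functional is less than the
prime $p$. A $p$-fold iterate has level at least $p$, so the group $\Z_p$ acts
freely on $Y_p$. We measure the size of $Y_p$ by an index, normalized so that
a sphere of dimension $2d-1$ has index $d$.

Suppose that there is just one prime closed characteristic $x$. Below the level
$p$ there are $p-1$ critical circles, and each raises the index by at most one.
On the other hand, we can concatenate $p$ copies of $x$, each with its own size
and phase. Unless all the copies agree, the result has corners and can be
pushed below $p$. This gives a sphere of index $p-1$ in $Y_p$, so the two
counts are equal.

Now displace the end point of each copy by a vector of length $r/p$, transverse
to $x$, so that the $p$ displacements form a regular polygon. The area gained
is about $r^2/4\pi$. If a displacement $v$ costs $o(|v|)$, the total cost tends
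to zero as $p\to\infty$. This produces one more circle of directions, and with
it a contradiction.

\smallskip
\textsc{Examples:}

\begin{enumerate}
\item For the ellipsoid with prime actions $1=a_1\le\dots\le a_n$, the index of
$Y_p$ is the number of pairs $(i,j)$ with $0<ja_i<p$. It exceeds $p-1$ exactly
when $a_2<p$. So the additional direction appears at the same moment as the
second orbit.

\item The product of a disc of area $1$ with a large ball has a whole family of
systoles, all translates of each other. Here a transverse displacement $v$
costs a positive multiple of $|v|$. Lemma~\ref{lem:opening} shows that such a
family of translates is the only obstruction to the estimate $o(|v|)$.

\item On the ellipsoid in $\R^4$ with $a_1=1$ and $a_2=2$, the set of all
actions is the same as on the ball, but the flow is not Zoll. Thus the
hypothesis of the Zoll Theorem has to refer to prime closed characteristics.
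\end{enumerate}

\section{Critical levels and the index}
\label{sec:levels}

Put $L(v)=\sup_y\{\omega(y,v)-H(y)\}$. This function is convex, positively
homogeneous of degree two, and bounded above and below by positive multiples
of $|v|^2$. By Legendre duality,
\begin{equation}\label{eq:legendre}
v\in J\partial H(y)\iff
L(v+v')\ge L(v)+\omega(y,v')\ \text{ for all }v' .
\end{equation}
In this case $L(v)=H(y)=\frac12\omega(y,v)$ by homogeneity.

Let $E$ be the space of $H^1$ maps $z:\R/\Z\to\R^{2n}$ of mean zero, with the
norm $\|z\|=\|\dot z\|_{L^2}$. Define
\[
I(z)=\int_0^1L(\dot z)\,dt,\qquad
A(z)=\frac12\int_0^1\omega(z,\dot z)\,dt,\qquad
G_a=I-aA .
\]
For $a>0$ let
\[
Y_a=\{z\in E: G_a(z)<0\},\qquad
Z_a=\{z\in E: A(z)=1,\ aA'(z)\in\partial I(z)\}.
\]
The sets $Y_a$ are open cones which increase with $a$. We give $Z_a$ the
topology of uniform convergence. By Lemma~\ref{lem:clarke}, $Z_a$ is compact
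and consists of the closed characteristics of action $a$, suitably normalized.
By the same lemma, $Y_a$ is empty for $a\le1$.

Let $p$ be an odd prime, and let $\Z_p$ act on $E$ by the time shift through
$1/p$. A fixed point with $A>0$ is the $p$-fold iterate of a loop, so it has
$I/A\ge p$. Hence \emph{the action on $Y_p$ is free}.

All cohomology below is \v{C}ech cohomology. For a metrizable space $X$ with a
free $\Z_p$-action, let $u\in H^2(X/\Z_p;\F_p)$ be the pullback of a generator
of $H^2(B\Z_p;\F_p)$, and set
\[
\ind X=\inf\{j\ge0: u^j=0\}.
\]
We use the following standard properties, cf.~\cite{FR,FH}.
\begin{itemize}
\item[(I1)] If there is an equivariant map $X\to X'$, then
$\ind X\le\ind X'$.
\item[(I2)] If $U,V$ are open and invariant, then
$\ind(U\cup V)\le\ind U+\ind V$.
\item[(I3)] Let $\Z_p$ act linearly and isometrically on a Banach space, and
freely on a compact invariant subset. Then this subset has an open invariant
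neighborhood with free action and the same index.
\item[(I4)] In a representation of dimension $2d$ without nonzero fixed
vectors, the boundary of an invariant convex body has index $d$.
\end{itemize}
Property (I2) is the cup product inequality, and (I4) is the cohomology of a
lens space.

\begin{lemma}\label{lem:density}
\textsc{(Density Lemma)} Suppose that only finitely many numbers $a<p$ are
actions of closed characteristics. Then every compact invariant set
$X\subset Y_p$ satisfies
\[
\ind X\le\sum_{a<p}\ind Z_a .
\]
\end{lemma}

\begin{proof}
Fix $0<a<p$. We first show that for all small $\varepsilon>0$
\begin{equation}\label{eq:step}
\ind Y_{a+\varepsilon}\le\ind Y_{a-\varepsilon}+\ind Z_a .
\end{equation}
We have $I=a$ on $Z_a$, so $Z_a\subset Y_p$ and the action on $Z_a$ is free.
By (I3), choose an open invariant neighborhood $\cO$ of $Z_a$ in
$C^0(\R/\Z,\R^{2n})$ with $\ind\cO=\ind Z_a$. If $Z_a$ is empty, let $\cO$ be
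empty. The open cone
\[
U=\{z\in Y_p: z/\sqrt{A(z)}\in\cO\}
\]
has index at most $\ind Z_a$.

Fix $\mu>a$. Since $|A|\le\|\cdot\|^2$, the function $G_a+\mu\|\cdot\|^2$ is
strongly convex. So for each $z\in E$ the function
$\zeta\mapsto G_a(\zeta)+\mu\|\zeta-z\|^2$ has a unique minimizer $Tz$. The map
$T$ is Lipschitz, positively homogeneous and equivariant, and
\begin{gather}
G_a(Tz)+\mu\|Tz-z\|^2\le G_a(z),\label{eq:prox1}\\
aA'(Tz)-2\mu\langle Tz-z,\cdot\,\rangle\in\partial I(Tz).\label{eq:prox2}
\end{gather}

We claim that $T$ maps $Y_{a+\varepsilon}\setminus U$ into $Y_{a-\varepsilon}$
if $\varepsilon$ is small. Otherwise there are $\varepsilon_i\to0$ and
$z_i\notin\cO$ such that, with $\zeta_i=Tz_i$,
\[
A(z_i)=1,\qquad G_a(z_i)<\varepsilon_i,\qquad
G_a(\zeta_i)\ge-\varepsilon_iA(\zeta_i).
\]
The sequences $z_i$ and $\zeta_i$ are bounded, and \eqref{eq:prox1} gives
$\|\zeta_i-z_i\|\to0$. Along a subsequence both converge weakly and uniformly
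to some $z$, with $A(z)=1$ and $z\notin\cO$. Uniform convergence implies that
$A'(\zeta_i)\to A'(z)$ in norm. Since $I$ is weakly lower semicontinuous, we
may pass to the limit in the subgradient inequality \eqref{eq:prox2}. We find
$aA'(z)\in\partial I(z)$, so $z\in Z_a\subset\cO$. This contradiction proves
the claim.

Thus $Y_{a+\varepsilon}$ is covered by the open sets $U$ and
$T^{-1}(Y_{a-\varepsilon})$, and \eqref{eq:step} follows from (I1) and (I2).

The inequality $\ind Y_b\le\sum_{a\le b}\ind Z_a$ holds for $b\le1$. If it
holds for all $b<a$, where $a<p$, then by \eqref{eq:step} it holds for all
$b\le a+\varepsilon$. It therefore holds for all $b<p$. Finally, the compact
set $X$ lies in $Y_b$ for some $b<p$.
\end{proof}

\section{The loop product for open arcs}
\label{sec:product}

We describe an arc by its velocity $\xi\in L^2([0,1],\R^{2n})$. Its
\emph{displacement} is $\int_0^1\xi\,dt$. Put
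\[
\cA(\xi)=\frac12\iint_{s<t}\omega(\xi(s),\xi(t))\,ds\,dt,\qquad
\cG(\xi)=\int_0^1L(\xi)\,dt-\cA(\xi).
\]
For a closed arc, $\cA$ is the enclosed area. For every arc,
$|\cA(\xi)|\le\|\xi\|_{L^2}^2$.

Let $\xi_1,\dots,\xi_p$ be arcs whose displacements $v_1,\dots,v_p$ have sum
zero. Their \emph{product} $z=\xi_1\bullet\dots\bullet\xi_p\in E$ is defined by
\[
\dot z\Big(\frac{j-1+t}{p}\Big)=\xi_j(t),\qquad 0\le t\le1,\quad 1\le j\le p .
\]
It depends continuously on the factors, and a cyclic permutation of the factors
shifts time by $1/p$. The polygon with successive edges $v_j$ has area
\[
S(v)=\frac12\sum_{i<j}\omega(v_i,v_j).
\]
Writing $\|v\|_1=\sum|v_j|$, we have
\begin{equation}\label{eq:polygon}
|S(v)|\le\tfrac14\|v\|_1^2,\qquad
S\big((e^{2\pi ij/p}w)_j\big)=\frac p4\cot\Big(\frac\pi p\Big)|w|^2
\quad(w\in\C^n).
\end{equation}
The second formula is the area of a regular $p$-gon.

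\begin{lemma}\label{lem:product}
\textsc{(Product Lemma)}
\begin{itemize}
\item[(a)] With the notation above,
\[
p\,G_p(\xi_1\bullet\dots\bullet\xi_p)=\sum_{j=1}^p\cG(\xi_j)-S(v).
\]
\item[(b)] If $x$ is a systole and $\eta$ is an arc with displacement $v$, then
\[
\cG(\dot x+\eta)=\omega(x(0),v)+B_x(\eta)-\cA(\eta),
\]
where
\[
B_x(\eta)=\int_0^1\big[L(\dot x+\eta)-L(\dot x)-\omega(x,\eta)\big]\,dt\ \ge0 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
For $z=\xi_1\bullet\dots\bullet\xi_p$ we have
\[
I(z)=\frac1p\sum_j\int_0^1L(\xi_j)\,dt,\qquad
A(z)=\frac1{p^2}\Big(\sum_j\cA(\xi_j)+S(v)\Big),
\]
which gives (a). For any closed loop $y$, expanding the double integral gives
\begin{equation}\label{eq:bilinear}
\cA(\dot y+\eta)=\cA(\dot y)+\int_0^1\omega\big(y(t)-y(0),\eta(t)\big)\,dt
+\cA(\eta).
\end{equation}
Take $y=x$ and use $\cA(\dot x)=1=L(\dot x)$. This proves the identity in (b).
The inequality $B_x\ge0$ is \eqref{eq:legendre}.
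\end{proof}

For closed factors, (a) says that a product of $p$ loops of level at most $1$
has level at most $p$. This is the analogue of the inequality for critical
levels of Chas--Sullivan products on which~\cite{HR} is based. The term $S(v)$
is what we gain by letting the factors open.

\begin{lemma}\label{lem:opening}
\textsc{(Opening Lemma)} Let $x$ be a systole, and suppose that $K$ has only
finitely many systoles. There are a nondecreasing function
$\kappa:[0,\infty)\to[0,\infty)$, with $\kappa(r)\to0$ as $r\to0$, and arcs
$\xi(\rho,\theta,v)$ of displacement $v$, depending continuously on
$(\rho,\theta,v)\in[\frac12,\frac32]\times\R\times\R^{2n}$, such that
\[
\cG\big(\xi(\rho,\theta,v)\big)\le\omega\big(\rho\,x(\theta),v\big)
+2|v|\,\kappa(2|v|).
\]
\end{lemma}

\begin{proof}
Consider the set of $c\in\R^{2n}$ for which $\dot x\in J\partial H(x+c)$ almost
everywhere. By \eqref{eq:legendre} it is convex. For each such $c$ we have
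$H(x+c)=L(\dot x)=1$, so $x+c$ is a systole. Different $c$ give systoles with
different means. Hence this set is $\{0\}$.

The functional $F(\eta)=B_x(\eta)+\|\eta\|_{L^2}^2$ is strongly convex and is
Lipschitz on bounded sets. Let $\eta(v)$ be its unique minimizer among arcs of
displacement $v$, and let $\phi(v)=F(\eta(v))$. The function $\phi$ is finite
and convex, hence continuous, and $\phi\ge0=\phi(0)$. Every arc $\eta$ of
displacement $v$ satisfies
\[
F(\eta)\ge\phi(v)+\|\eta-\eta(v)\|_{L^2}^2 .
\]
Applying this to $\eta=\eta(v')+v-v'$ shows that $\eta(v')\to\eta(v)$ as
$v'\to v$.

Suppose that $\omega(c,\cdot)$ is a subgradient of $\phi$ at $0$. Then
$F(\eta)\ge\int\omega(c,\eta)$ for all $\eta$. For $0<t<1$, convexity gives
\[
B_x(\eta)\ge\frac{B_x(t\eta)}t\ge\int_0^1\omega(c,\eta)-t\|\eta\|_{L^2}^2 .
\]
Letting $t\to0$, we obtain
\[
\int_0^1\big[L(\dot x+\eta)-L(\dot x)-\omega(x+c,\eta)\big]\,dt\ge0
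\qquad\text{for all }\eta .
\]
By \eqref{eq:legendre} this means that $\dot x\in J\partial H(x+c)$ almost
everywhere, so $c=0$. A finite convex function with a single subgradient at a
point is differentiable there. Therefore
\[
\kappa(r)=\sup_{0<|v|\le r}\frac{\phi(v)}{|v|}
\]
tends to $0$ with $r$. We put $\kappa(0)=0$.

Extend $\eta(v)$ periodically and set
\[
\xi(\rho,\theta,v)(t)=\rho\,\big[\dot x+\eta(v/\rho)\big](t+\theta).
\]
This arc has displacement $v$ and depends continuously on the parameters. Apply
Lemma~\ref{lem:product}(b) to the systole $x(\cdot+\theta)$. The quantities
$B_x(\eta)$ and $\|\eta\|_{L^2}$ do not change when $x$ and $\eta$ are shifted
together. Using $|\cA(\eta)|\le\|\eta\|^2_{L^2}$ and homogeneity, we get
\[
\cG(\xi)\le\omega(\rho\,x(\theta),v)+\rho^2\phi(v/\rho).
\]
The last term is at most $2|v|\,\kappa(2|v|)$.
\end{proof}

\section{Proof of the Second Orbit Theorem}
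\label{sec:second}

Suppose that there are finitely many systoles and no other prime closed
characteristics. Then $Z_a$ is empty unless $a$ is an integer, and each $Z_m$
is a finite union of disjoint circles. Such a set has index $1$. By the Density
Lemma~\ref{lem:density}, for every odd prime $p$,
\begin{equation}\label{eq:upper1}
\ind X\le p-1\qquad\text{for all compact invariant }X\subset Y_p .
\end{equation}
We will contradict this for large $p$.

\smallskip
\textsc{Choice of constants:}
\smallskip

Let $x$ be a systole. Shift time so that $x$ is differentiable at $0$ and
$\omega(x(0),\dot x(0))=2$. After a linear symplectic change of coordinates,
the plane spanned by $x(0)$ and $\dot x(0)$ is the first coordinate line $V$ of
$\C^n$. Let $W$ be the second coordinate line. This is where we use $n\ge2$.

Take $\kappa$ and $\xi(\rho,\theta,v)$ from the Opening
Lemma~\ref{lem:opening}, and write $\psi(r)=2r\,\kappa(2r)$. For small
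$\delta=\alpha\,x(0)+\theta\,\dot x(0)\in V$ put
$\xi[\delta,v]=\xi(1+\alpha,\theta,v)$. We have
\[
(1+\alpha)\,x(\theta)=x(0)+\delta+o(|\delta|).
\]
So there is $s>0$ such that $\xi[\delta,v]$ is defined for $|\delta|\le s$, and
\begin{equation}\label{eq:block}
\cG(\xi[\delta,v])\le\omega(x(0),v)+\omega(\delta,v)
+\tfrac1{100}|\delta|\,|v|+\psi(|v|).
\end{equation}
Next choose $\beta\in(0,1]$ so small that
\begin{equation}\label{eq:beta}
2\beta+\frac4s\,\kappa(4\beta s)\le\frac3{100}.
\end{equation}
Neither $s$ nor $\beta$ depends on $p$.

\smallskip
\textsc{A sphere of index $p$:}
\smallskip

For a prime $p\ge5$ let
\[
D=\Big\{(\delta,w)\in V^p\times W:\ \sum_j\delta_j=0,\ \
\max_j|\delta_j|\le s,\ \ |w|\le s\Big\}.
\]
This is a convex body in a vector space of dimension $2p$. The generator of
$\Z_p$ acts by $\delta_j\mapsto\delta_{j+1}$ and $w\mapsto e^{2\pi i/p}w$, with
no fixed vector other than $0$. By (I4), $\ind\partial D=p$.

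For $(\delta,w)\in D$ define weights
\[
t_j=\max\Big\{0,\frac{2|\delta_j|}s-1\Big\},\qquad
\tau_j=\frac{t_j}{\max\{1,\sum_it_i\}},\qquad
\tau=\sum_j\tau_j .
\]
They are continuous in $\delta$. We have $\tau\le1$, with equality if
$\max|\delta_j|=s$. Moreover $\tau_j>0$ only if $|\delta_j|>s/2$. Define
displacements $v_j=a_j+b_j+c_j$ by
\[
a_j=-\frac1pJ\delta_j,\qquad
b_j=b_j'-\frac1p\sum_ib_i',\qquad
b_j'=-\beta\tau_jJ\delta_j,\qquad
c_j=\frac1p\,e^{2\pi ij/p}w .
\]
The term $a$ lowers the level when $\delta$ is spread over many factors, and
$b$ does so when $\delta$ is concentrated on a few. The term $c$ is the regular
polygon. Since $\sum v_j=0$, the formula
\[
f(\delta,w)=\xi[\delta_1,v_1]\bullet\dots\bullet\xi[\delta_p,v_p]
\]
defines a continuous equivariant map $f:D\to E$. By
Lemma~\ref{lem:product}(a) and \eqref{eq:block},
\begin{equation}\label{eq:four}
p\,G_p(f)\le\sum_j\omega(\delta_j,v_j)+\frac1{100}\sum_j|\delta_j||v_j|
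-S(v)+\sum_j\psi(|v_j|).
\end{equation}

We estimate the four terms. Let $\sigma^2=\frac1p\sum|\delta_j|^2$, and note
that
\[
\|a\|_1\le\sigma,\qquad\|b'\|_1\le\beta\tau s,\qquad\|b\|_1\le2\beta\tau s .
\]
Since $\sum\delta_j=0$ and $\omega(V,W)=0$,
\[
\sum_j\omega(\delta_j,v_j)=-\sigma^2-\beta\sum_j\tau_j|\delta_j|^2
\le-\sigma^2-\tfrac14\beta\tau s^2 .
\]
For the second term,
\[
\sum_j|\delta_j||v_j|\le\sigma^2+2\beta\tau s^2+\sigma|w|
\le\tfrac32\sigma^2+2\beta\tau s^2+\tfrac12|w|^2 .
\]
The vectors $a_j+b_j$ lie in $V$ and the $c_j$ lie in $W$, so
$S(v)=S(a+b)+S(c)$. We have $\cot(\pi/p)\ge p/4$ for $p\ge5$. Hence
\eqref{eq:polygon} gives
\[
-S(v)\le\tfrac14(\sigma+2\beta\tau s)^2-\tfrac1{16}|w|^2
\le\tfrac12\sigma^2+2\beta^2\tau s^2-\tfrac1{16}|w|^2 .
\]
Finally $|v_j|\le|b_j'|+3s/p$. Since $\psi$ is nonnegative and nondecreasing,
it follows that $\psi(|v_j|)\le\psi(2|b_j'|)+\psi(6s/p)$. Summing over $j$,
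\[
\sum_j\psi(|v_j|)\le4\beta\tau s\,\kappa(4\beta s)+12s\,\kappa(12s/p).
\]

Insert these bounds into \eqref{eq:four}. The coefficient of $\sigma^2$ is
negative, and with \eqref{eq:beta} we obtain
\[
p\,G_p(f(\delta,w))\le-\tfrac1{20}|w|^2-\tfrac15\beta\tau s^2
+12s\,\kappa(12s/p).
\]
At each point of $\partial D$ we have $|w|=s$ or $\tau=1$. The last term tends
to $0$ as $p\to\infty$. Thus for every large prime $p$ the map $f$ sends
$\partial D$ into $Y_p$. By (I1) the compact set $f(\partial D)$ has index at
least $p$, contradicting \eqref{eq:upper1}. This proves
Theorem~\ref{thm:second}. \qed

\begin{proof}[Proof of Corollary~\ref{cor:two}]
If all closed characteristics had the same image, then by
Lemma~\ref{lem:image} they would all be iterates of one systole. This is
excluded by Theorem~\ref{thm:second}.
\end{proof}

\section{Proof of the Zoll Theorem}
\label{sec:zoll}

Assume the hypotheses of Theorem~\ref{thm:zoll}. Away from the origin, $H$ and
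$L$ are smooth and have positive definite Hessians. Let $\varphi^t$ be the flow
of $J\nabla H$ on $\R^{2n}\setminus\{0\}$. It commutes with dilations. Put
\[
Z=\{y\in\partial K:\varphi^1(y)=y\},\qquad
N_y=\ker\big(d\varphi^1(y)-\mathrm{id}\big)\subset\R^{2n}\quad(y\in Z).
\]
The set $Z$ is compact and nonempty. Every closed orbit has least period $1$,
so the flow defines a free circle action on $Z$. We must show that
$Z=\partial K$.

Let $M=Z/S^1$, and let $e\in H^2(M;\Z)$ be the Euler class. It is nilpotent,
because $M$ has a finite trivializing cover. Let $k\ge1$ be the least integer
with $e^k=0$ in $H^{2k}(M;\Q)$.

\begin{lemma}\label{lem:upper}
For all sufficiently large primes $p$, every compact invariant set
$X\subset Y_p$ has $\ind X\le k(p-1)$.
\end{lemma}

\begin{proof}
Since $M$ is compact, $H^*(M;\Q)=H^*(M;\Z)\otimes\Q$. So $e^k$ is a torsion
class, and its reduction mod $p$ vanishes for large $p$.

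Let $1\le m<p$. Associate with $y\in Z$ the loop
$t\mapsto m^{-1/2}\varphi^{mt}(y)$ minus its mean. By Lemma~\ref{lem:clarke}
this maps $Z$ onto $Z_m$. The map is injective because $\nabla H$ is, so it is
a homeomorphism. It carries $\varphi^{m/p}$ to the time shift through $1/p$. As
$m$ is prime to $p$, the class $u$ on $Z_m/\Z_p$ is a nonzero multiple of the
pullback of $e$ mod $p$. Hence $\ind Z_m\le k$. All other sets $Z_a$ with $a<p$
are empty, and the Density Lemma~\ref{lem:density} applies.
\end{proof}

\begin{lemma}\label{lem:resonance}
\textsc{(Resonance Lemma)} Let $y\in Z$.
\begin{itemize}
\item[(a)] We have $\dim N_y\le2k$.
\item[(b)] If $N_y$ contains a symplectic subspace $V$ of dimension $2k$, then
$k=n$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $x(t)=\varphi^t(y)$. For $\delta\in N_y$, the field
$Y_\delta(t)=d\varphi^t(y)\delta$ is $1$-periodic. Differentiating the identity
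$L'(J\nabla H(y'))=\omega(y',\cdot)$ at $y'=x(t)$ gives
\[
L''(\dot x)(\dot Y_\delta,\cdot)=\omega(Y_\delta,\cdot).
\]
For $v\in\R^{2n}$ consider the arc $\eta=\dot Y_\delta+v$, whose displacement
is $v$. Put $q(v)=\frac12\int_0^1L''(\dot x)(v,v)\,dt$. Taylor's formula and
\eqref{eq:bilinear} give
\begin{align*}
B_x(\eta)&=\cA(\dot Y_\delta)+\int_0^1\omega(Y_\delta,v)\,dt+q(v)
+O(|\delta|^3+|v|^3),\\
\cA(\eta)&=\cA(\dot Y_\delta)+\int_0^1\omega(Y_\delta-\delta,v)\,dt .
\end{align*}
Now take $\delta\in N_y^p$ and $v\in(\R^{2n})^p$ with $\sum v_j=0$, and form
the product $z(\delta,v)$ of the arcs $\dot x+\dot Y_{\delta_j}+v_j$. The map
$z$ is equivariant for cyclic permutations. By the Product
Lemma~\ref{lem:product}, for fixed $p$,
\[
p\,G_p(z(\delta,v))=Q(\delta,v)+O(|\delta|^3+|v|^3),
\]
where $Q$ is the quadratic form
\[
Q(\delta,v)=\sum_j\omega(\delta_j,v_j)+\sum_jq(v_j)-S(v).
\]

Suppose that $Q$ is negative definite on an invariant subspace of dimension
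$2d$ without nonzero fixed vectors. Then $z$ maps a small sphere in this
subspace into $Y_p$. By (I1), (I4) and Lemma~\ref{lem:upper}, for large $p$
this forces
\begin{equation}\label{eq:dbound}
d\le k(p-1).
\end{equation}

(a) Fix a large prime $p$. Restrict $Q$ to the pairs
$(\delta,-\varepsilon J\delta)$ with $\sum\delta_j=0$. There
$Q=-\varepsilon|\delta|^2+O(\varepsilon^2|\delta|^2)$, which is negative
definite for small $\varepsilon>0$. This subspace has dimension
$(p-1)\dim N_y$, so (a) follows from \eqref{eq:dbound}.

(b) Suppose that $k<n$. The symplectic complement of $V$ then contains vectors
$f_1,f_2$ with $\omega(f_1,f_2)=1$. For $c\in\C$ put
\[
w_j(c)=\operatorname{Re}(e^{2\pi ij/p}c)\,f_1
+\operatorname{Im}(e^{2\pi ij/p}c)\,f_2 .
\]
These vectors have sum zero. By \eqref{eq:polygon} there is a constant $C$,
independent of $p$, with
\[
Q(0,w(c))\le p\Big(C-\frac14\cot\frac\pi p\Big)|c|^2 .
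\]
Fix a prime $p$ so large that \eqref{eq:dbound} applies and the right hand side
is at most $-|c|^2$.

Restrict $Q$ to the pairs $(\delta,-\varepsilon J\delta+w(c))$ with
$\delta\in V^p$ and $\sum\delta_j=0$. Since $\omega(\delta_j,w_j(c))=0$,
\[
Q\le-\varepsilon|\delta|^2-|c|^2
+O\big(\varepsilon^2|\delta|^2+\varepsilon|\delta||c|\big).
\]
For small $\varepsilon>0$ this is negative definite. The subspace is invariant,
has no nonzero fixed vector, and has dimension $2k(p-1)+2$. This contradicts
\eqref{eq:dbound}.
\end{proof}

So far $Z$ could be very irregular. The bound in part (a) is sharp enough to
force it to contain a manifold.

\begin{lemma}\label{lem:manifold}
The set $Z$ contains a nonempty closed invariant smooth submanifold $Z'$ of
dimension $2k-1$. At some point $y\in Z'$ the subspace $V=\R y\oplus T_yZ'$ is
symplectic.
\end{lemma}

\begin{proof}
The rational class $e^{k-1}$ is nonzero on $M$. By Zorn's lemma and the
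continuity of \v{C}ech cohomology, there is a minimal closed subset
$M'\subset M$ on which it is nonzero. Let $Z'\subset Z$ be the preimage of
$M'$.

Fix $y\in Z'$ and a small open disc $\Delta\subset\partial K$ through $y$,
transverse to the flow. The orbit of $y$ has least period $1$. So if $\Delta$
is small enough, each orbit in $Z$ meets $\Delta$ at most once. Thus
$O=Z'\cap\Delta$ is identified with a nonempty open subset of $M'$, and it
consists of fixed points of the return map $P$.

The map $d\varphi^1(y)$ fixes the vectors $y$ and $J\nabla H(y)$, which span a
symplectic plane. On the symplectic complement of this plane it is conjugate to
$dP(y)$. By Lemma~\ref{lem:resonance}(a),
\[
d:=\dim\ker(dP(y)-\mathrm{id})=\dim N_y-2\le2k-2 .
\]
Apply the implicit function theorem to a maximal set of components of
$P-\mathrm{id}$ with independent differentials at $y$. After shrinking
$\Delta$, the set $O$ is a closed subset of a submanifold
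$\Delta'\subset\Delta$ diffeomorphic to $\R^d$.

By minimality, $e^{k-1}$ vanishes on $M'\setminus O$. The exact sequence of the
pair gives $H^{2k-2}_c(O;\Q)\ne0$. By Alexander duality this group is
$H_{d-(2k-2)}(\R^d,\R^d\setminus O;\Q)$. It can be nonzero only if $d=2k-2$ and
$O=\Delta'$. Hence near $y$ the set $Z'$ is swept out by $\Delta'$ under the
flow. So $Z'$ is a closed smooth submanifold of dimension $2k-1$.

The form $\lambda=\frac12\omega(y,dy)$ is invariant under the flow and equals
$1$ on its generator. It is therefore a connection form for the circle bundle
$Z'\to M'$. Its curvature $d\lambda=\omega$ represents $\pm e$ in de Rham
cohomology. Since $e^{k-1}\ne0$ on $M'$, there is a point $y\in Z'$ at which
$\omega$ is nondegenerate on $T_yZ'\cap\ker\lambda$. The space $V$ is the
$\omega$-orthogonal sum of this space and the plane spanned by $y$ and
$J\nabla H(y)$. So $V$ is symplectic.
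\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zoll}]
Take $Z'$, $y$ and $V$ from Lemma~\ref{lem:manifold}. The map $\varphi^1$ is
the identity on the cone over $Z'$, so $V\subset N_y$. By
Lemma~\ref{lem:resonance}(b), $k=n$. Thus $Z'$ is a nonempty closed submanifold
of full dimension in the connected manifold $\partial K$. It follows that
$Z=Z'=\partial K$.
\end{proof}

\section{Appendix A}
\label{sec:appendix}

The first lemma is Clarke's dual action principle~\cite{Cl79,Cl81}, in the form
used above.

\begin{lemma}\label{lem:clarke}
Let $K$ be any convex body.
\begin{itemize}
\item[(a)] The elements of $Z_a$ are exactly the loops
$t\mapsto a^{-1/2}x(at)$ minus their means, where $x$ is a parametrized closed
characteristic of action $a$. They satisfy $I=a$.
\item[(b)] The set $Z_a$ is compact in the topology of uniform convergence.
\item[(c)] The minimum of $I/A$ on $\{A>0\}$ is attained, and it is the least
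action of a closed characteristic.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We have $A'(z)\zeta=\int\omega(z,\dot\zeta)$. By the Hahn--Banach theorem
and \eqref{eq:legendre}, the subgradients of $I$ at $z$ are the functionals
$\zeta\mapsto\int\omega(y,\dot\zeta)$, where $y\in L^2$ and
$\dot z\in J\partial H(y)$ almost everywhere. So $aA'(z)\in\partial I(z)$ if
and only if $y=az+c$ satisfies $\dot y\in aJ\partial H(y)$ for some constant
$c$.

Such a curve $y$ is Lipschitz. At a time where $y$ and $H\circ y$ are both
differentiable, the derivative of $H\circ y$ equals $\langle\chi,\dot y\rangle$
for every $\chi\in\partial H(y)$. Taking $\chi=-J\dot y/a$ shows that
$H\circ y$ is a constant $h$. Then $A(z)=h/a$ and $I(z)=h$. Thus $A(z)=1$ means
$h=a$, and in that case $x(t)=a^{-1/2}y(t/a)$ is a closed characteristic of
action $a$. Each step can be reversed.

(b) By (a), $Z_a$ is bounded in $E$. It is weakly closed, by the limit argument
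in the proof of Lemma~\ref{lem:density}. Weak convergence in $E$ implies
uniform convergence.

(c) The functional $I$ is coercive and weakly lower semicontinuous, and $A$ is
weakly continuous. So $I$ has a minimum $\ell>0$ on $\{A=1\}$. A minimizer also
minimizes $G_\ell$ on $E$, hence lies in $Z_\ell$. By (a), no closed
characteristic has action less than $\ell$.
\end{proof}

Solutions of the characteristic inclusion need not be unique, so the next fact
requires a short argument.

\begin{lemma}\label{lem:image}
Let $x$ be a systole. A closed characteristic $y$ whose image lies in the image
of $x$ is an iterate of $x$.
\end{lemma}

\begin{proof}
The loop $x$ is embedded, since a double point would cut off a closed
characteristic of smaller action. So $y(t)=x(\tau(t))$ for a continuous
function $\tau:\R\to\R$. The speed of any characteristic lies almost everywhere
between two positive constants. For $s,t$ close together, the path $y|_{[s,t]}$
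covers the arc of $x$ between $\tau(s)$ and $\tau(t)$. Comparing lengths shows
that $\tau$ is Lipschitz.

Since $\omega(y,\dot y)=2$, we have
\[
\omega(y(s),y(t))=2(t-s)+O(|t-s|^2),
\]
and the same holds for $x$. Hence $\tau(t)-\tau(s)=t-s+O(|t-s|^2)$. Therefore
$\tau(t)=t+\mathrm{const}$.
\end{proof}

\end{document}
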